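\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\lp}{\lessapprox}
\newcommand{\gp}{\gtrapprox}
\newcommand{\tO}{\widetilde O}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title[Properly embedded free boundary minimal surfaces]{Existence of properly embedded free boundary minimal surfaces without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
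\subjclass{53A10 (primary) 49Q20, 58E12 (secondary)}

\begin{abstract}
We prove that every compact Riemannian three-manifold with boundary, in particular every smooth compact domain in $\R^3$, contains a properly embedded free boundary minimal surface. No convexity or genericity is assumed. We also confirm a conjecture of Li and Zhou by giving a domain whose min-max hypersurface is not proper.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth compact connected Riemannian manifold with $\partial M\neq\emptyset$, regarded as a domain in a closed manifold of the same dimension. All hypersurfaces are smooth and compact, and $|\Si|$ denotes the area of $\Si$.

\begin{definition}
An embedded hypersurface $\Si\subset M$ with (possibly empty) boundary $\partial\Si\subset\partial M$ is a \emph{free boundary minimal hypersurface} if its mean curvature vanishes and it is orthogonal to $\partial M$ along $\partial\Si$. Its \emph{touching set} is $Z=(\Si\setminus\partial\Si)\cap\partial M$. It is \emph{properly embedded} if $Z=\emptyset$.
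\end{definition}

The constrained free boundary problem, which goes back to Almgren \cite{Alm}, asks for such a hypersurface in an arbitrary $M$. Our main result solves it for three-manifolds in the class of properly embedded surfaces.

\begin{theorem}[Existence of proper solutions]\label{T:main}
Every smooth compact Riemannian three-manifold with boundary contains a properly embedded free boundary minimal surface. In particular, every smooth compact domain $M\subset\R^3$ contains an embedded minimal surface $\Si$ which meets $\partial M$ orthogonally and satisfies $\Si\cap\partial M=\partial\Si\ne\emptyset$.
\end{theorem}

The surface cannot always be taken to be the mountain pass solution. This was conjectured by Li and Zhou \cite[Conjecture 1.5]{LZ}, and it is our second result.

\begin{theorem}[A non-proper min-max hypersurface]\label{T:example}
Let $2\le n\le 6$. For small $\ep>0$,
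\[
M=\{(x,z)\in\R^n\times\R:\ |x|\le1,\ (1-|x|^2)(z+|x|^2)\ge\ep z^{2n+2}\}
\]
is a smooth compact domain. Its only one-parameter min-max free boundary minimal hypersurface is the disc $M\cap\{z=0\}$, which touches $\partial M$ at the origin.
\end{theorem}

The minimal discs found by Struwe \cite{Str} may leave the domain. Gr\"uter and Jost \cite{GJ} found embedded discs inside convex bodies. The nonconvex case was taken up in \cite{Jost} and \cite{Li}, but these arguments do not account for touching; see \cite[Section 1.1]{LZ}. Li and Zhou \cite{LZ} then developed a min-max theory for every $M$ with $3\le\dim M\le7$, one ingredient being their boundary maximum principle \cite{LZmax}. Their existence theorem was extended to all dimensions by Bellettini, Li, Parise and Sarnataro \cite{BLPS}, and Wang \cite{Wang} obtained infinitely many solutions. In all three results the solutions may touch $\partial M$. Proper solutions were known when $\partial M$ is strictly mean convex, by the maximum principle \cite{White}, and for generic metrics, by Guang, Li, Wang and Zhou \cite{GLWZ}. They were not expected to exist in every domain \cite[discussion after Conjecture 1.5]{LZ}. The analogue of Theorem \ref{T:main} for planar domains is false by an example of Bos \cite{Bos}. We do not know whether it holds when $\dim M\ge4$.

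The proof of Theorem \ref{T:main} has two parts. Suppose that there is no proper solution. We first show that some min-max surface $\Si$ is degenerate stable, touches $\partial M$ on one side only, and loses area when pushed to the other side. We then take many copies of $\Si$ on that other side, join consecutive copies by one small neck, and attach the last copy to $\partial M$ by a half-catenoid near the touching set. This stack behaves like a hanging chain. The loss of area pulls it away from $\partial M$ and the necks hold it back. We find an equilibrium, and it does not touch $\partial M$. The main difficulty is that the loss of area may vanish to infinite order and oscillate, and that nothing is known about $Z$. We therefore place the necks by minimization, and use an average over energy levels to find a chain whose area is strictly concave under stretching.

The first part uses the catenoid estimate of Ketover, Marques and Neves \cite{KMN}; compare the exclusion of self-touching in \cite{BW} and the sweepouts in \cite{GWZ2}. Modelling sheets by Green's functions comes from the doubling constructions of Kapouleas \cite{Kap}. Stacks in symmetric or flat spaces appear in \cite{Wiy,CT,CSW}. Here there is no symmetry, and the number of sheets must grow as the necks shrink.

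Section \ref{S:fol} finds the degenerate surface. Section \ref{S:stack} constructs the stacks and reduces the problem to finite dimensions. Theorems \ref{T:main} and \ref{T:example} are proved in Sections \ref{S:main} and \ref{S:example}.

\section{Degenerate Foliations}\label{S:fol}

In this section $\dim M=3$, a \emph{solution} is a connected free boundary minimal surface, and we assume:
\begin{equation}\label{E:star}
\text{$M$ contains no properly embedded solution.}
\end{equation}
Let $P(E)$ be the perimeter of a set $E$ in the interior of $M$. Let $\omega>0$ be the one-parameter width of $M$ with $\mathbb Z_2$ coefficients. It is continuous in the metric. We use three known results.
\begin{itemize}
\item[(F1)] There is a solution of area at most $\omega$ whose Morse index away from its touching set is at most one \cite[Theorem 2.1]{GLWZ}. Also $\omega\le\sup_sP(E_s)$ for every $L^1$-continuous path $E_s$ from $\emptyset$ to $M$ without concentration of mass \cite[Theorems 4.12 and 4.14]{LZ}.
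\item[(F2)] Solutions with bounded area and index at most $I$ subconverge to a solution, smoothly and with finite multiplicity away from at most $I$ points \cite[Theorem 1.1]{GWZ}. As in \cite{GLWZ}, the metrics may vary and converge smoothly. By monotonicity the convergence also holds in Hausdorff distance.
\item[(F3)] If $E$ minimizes $P$ in a neighborhood of each point of a relatively open subset of $M$, then there the closure of $\partial E\setminus\partial M$ is a smooth minimal surface, orthogonal to $\partial M$ wherever it meets $\partial M$ \cite{Gr,DM}.
\end{itemize}

By (F3) and \eqref{E:star}, only $\emptyset$ and $M$ minimize $P$ near every point. Minimizing in a homology class shows likewise that $H_2(M,\partial M;\mathbb Z_2)=0$. So for each solution $\Si$, the set $\Si\setminus\partial M$ bounds a region $\Omega$ in the interior of $M$. Near a touching point, one side of $\Si$ is a half-ball in the interior of $M$, and it lies either in $\Omega$ or in its complement. Hence $\Si$ is two-sided.

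Extend its unit normal to a vector field tangent to $\partial M$ near $\partial\Si$. The flow gives a collar $\Si\times(-t_0,t_0)$ in which
\[
M=\{(x,t):-b_-(x)\le t\le b_+(x)\},\qquad \Omega=M\cap\{t>0\}.
\]
Here $b_\pm:\Si\to[0,\infty]$ is smooth near its zero set $Z_\pm$ and bounded away from zero outside any neighborhood of it. The sets $Z_\pm$ are disjoint compact subsets of $\Si\setminus\partial\Si$, and $Z_+\cup Z_-=Z\neq\emptyset$. Write the second variation as
\[
Q_\Si(v)=-\int_\Si v\,\mathcal Lv+\int_{\partial\Si}v\,\mathcal Rv,
\]
with $\mathcal L$ the Jacobi operator and $\mathcal R$ its Robin boundary operator. We call $\Si$ \emph{stable} if $Q_\Si\ge0$ on all of $C^\infty(\Si)$.

Call a set $B\ne M$ a \emph{barrier} if each point of $M$ has a neighborhood $U$ such that $P(B)\le P(B\cup A)$ for all $A\subset U$.

\begin{lemma}\label{L:descent}
For any $\eta>0$, a barrier $B$ can be joined to $\emptyset$ by an $L^1$-continuous path without concentration of mass along which $P\le P(B)+\eta$.
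\end{lemma}

\begin{proof}
Fix $\delta>0$. Consider the subsets of $B$ which can be reached from $B$ by finitely many steps of $L^1$-length less than $\delta$, through subsets of $B$ with $P\le P(B)$. This family is compact in $L^1$. Let $E$ minimize $P$ in it. If $E'$ differs from $E$ only in a small ball, then
\[
P(E')\ge P(E'\cap B)+P(E'\cup B)-P(B)\ge P(E'\cap B)\ge P(E).
\]
Hence $E=\emptyset$.

It remains to interpolate between two consecutive sets $E,E'$ (compare \cite{CL}). Cover $M$ by balls $B_j$ with bounded overlap and radii in $(r,2r)$. Choose the radii so that the spheres carry no perimeter of $E$ or $E'$ and meet $E\triangle E'$ in total area at most $C\delta/r$. Replace $E$ by $E'$ in the cells $B_j\setminus\bigcup_{k<j}B_k$ one at a time, beginning with the cells where $E'$ has the smaller perimeter. In each cell, first delete $E$ inside a growing concentric ball, then insert $E'$ in the same way. Mass does not concentrate, and $P\le P(B)+C\delta/r+Cr^2$ throughout. Take $r$ and then $\delta$ small.
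\end{proof}

\begin{lemma}\label{L:sweep}
If a solution $\Si$ is unstable, or if $Z_+$ and $Z_-$ are both nonempty, then $\omega<|\Si|$.
\end{lemma}

\begin{proof}
We define two positive functions $u_\pm$. If $Z_\pm\ne\emptyset$, fix $z_\pm\in Z_\pm$ and solve $(\Lambda-\mathcal L)u_\pm=\delta_{z_\pm}$, $\mathcal Ru_\pm=-u_\pm$, with $\Lambda$ large. If $Z_\pm=\emptyset$, then $\Si$ is unstable, and we let $u_\pm$ be the positive minimizer $\varphi$ of $Q_\Si(v)/(\int_\Si v^2+\int_{\partial\Si}v^2)$. In both cases $\mathcal Lu_\pm\ge cu_\pm$ away from the pole, and $\mathcal Ru_\pm<0$. Let $E(v)$ equal $M\cap\{t>v(x)\}$ in the collar and $\Omega$ outside it.

\smallskip
\textit{Claim 1: For small $\ep$, the sets $E(\ep u_+)$ and $M\setminus E(-\ep u_-)$ are barriers.}

By symmetry we treat the first. Let $\nu$ be the unit normal, pointing towards $\Si$, of the foliation by the graphs of $v=su_+$, $\ep/2<s<2\ep$. As $\partial_t$ is normal to $\Si$,
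\[
\Div\nu=\mathcal Lv+O\big(v^2+|\nabla v|^2+(|v|+|\nabla v|^2)|\nabla^2v|\big).
\]
Away from the pole the error is $O(\ep^2)$. At a small distance $r$ from the pole, the graph lies in $M$ only if $v\le Cr^2$. The error is then $O(\ep)$, while $u_+$ is large. Thus $\Div\nu>0$ in $M$. Moreover $\nu$ points into $M$ along $\partial M$. This is clear near $Z_+$ and follows from $\mathcal Ru_+<0$ near $\partial\Si$. The divergence theorem proves the claim.

\smallskip
\textit{Claim 2: If $v=\ep(a_+u_+-a_-u_-)$ with $a_\pm\ge0$ and $\max a_\pm=1$, then $P(E(v))\le|\Si|-c\ep^2$.}

The area element of the graph is at most $1+C(v^2+\min\{|\nabla v|,|\nabla v|^2\})$, and the integral of the second term is $O(\ep^2|\log\ep|)$. Suppose that a Green's function occurs in $v$ with coefficient at least $|\log\ep|^{-2/3}$. Then the graph lies outside $M$ over the disc of radius $\sqrt\ep$ about its pole. This saves area $c\ep$, which is enough. Otherwise $v=\ep(\pm\varphi+v')$, where $v'\to0$ in $H^1$ outside the disc of radius $\ep^2$ about the pole. That disc contributes $O(\ep^3)$. So $P(E(v))\le|\Si|+\frac12\ep^2Q_\Si(\varphi)+o(\ep^2)$, and the claim follows.

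\smallskip
Claim 2 joins $E(\ep u_+)$ to $E(-\ep u_-)$ below the level $|\Si|$. These graphs have area $O(r)$ in balls of radius $r$, so mass does not concentrate. Claim 1 and Lemma \ref{L:descent} continue the path to $\emptyset$ and to $M$. Now apply (F1).
\end{proof}

A stable solution $\Si$ lies in a canonical foliation (compare \cite{Amb}). Indeed, the map $(v,c)\mapsto(\mathcal Lv+c,\mathcal Rv,\int_\Si v)$ is Fredholm of index zero between the usual H\"older spaces. An element of its kernel has $Q_\Si(v)=0$, so $v$ is a multiple of the first eigenfunction, and hence $v=0$. For the preimage of $(0,0,1)$ we have $v>0$, by stability and the maximum principle. The implicit function theorem gives a foliation $\{\Si_t\}$ of a thinner collar by surfaces of constant mean curvature, orthogonal to $\partial M$ near $\partial\Si$. Every solution which is a small graph over $\Si$ is a leaf.

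We use the orthogonal trajectories as new coordinates, as in \cite[Lemma 2.1]{LZmax}. With $V(t)=|\Si|-|\Si_t|$, the metric and the area form of the leaves satisfy
\begin{equation}\label{E:metric}
g=g_t+\phi_t^2\,dt^2,\qquad \partial_t\,dA_t=-V'(t)\,dm_t,\qquad dm_t:=\frac{\phi_t\,dA_t}{\int_\Si\phi_t\,dA_t}.
\end{equation}
A leaf $\Si_t$ with $t\neq0$ small either leaves $M$ or is properly embedded, so it is not a solution. By (F2) with $I=0$, there are therefore only finitely many stable solutions of area at most $\omega$.

\begin{proposition}\label{P:hang}
Under \eqref{E:star}, there is a stable solution $\Si$ for which, after a choice of normal, $Z_+=\emptyset$, $Z_-\ne\emptyset$, and $V'(t)>0$ for all small $t>0$.
\end{proposition}

\begin{proof}
By Lemma \ref{L:sweep}, each solution of area at most $\omega$ is stable and has $Z_+=\emptyset$ for one choice of normal. Its leaves with $t>0$ are proper, so $V'(t)\neq0$. Suppose that $V'(t)<0$ for each of these finitely many solutions.

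Choose a smooth function $\zeta$ on $M$ which near each of them has the form $t\chi(x)$. Here $\chi\ge0$ is a nonzero bump function supported away from the other solutions. For the metric $e^{2\ep\zeta}g$, the regions $\{t\le s\}$ with $s\ge0$ small are mean convex along $\Si_s$, and $\Si_s$ is not minimal. Let $\Ga_\ep$ be given by (F1) for this metric. By (F2), a sequence of them converges as $\ep\to0$ to one of our solutions $\Si$. The function $t$ cannot have a maximum at a point of $\partial\Ga_\ep$ near $Z_-$, because it increases along the inner normal of $\partial M$ there. The strong maximum principle and the Hopf lemma then give $\Ga_\ep\subset\{t<0\}$.

Fix $z\in Z_-$. Then $0<\dist(z,\Ga_\ep)\to0$. Rescale about $z$ to make this distance one. By the monotonicity formula \cite[Section 2.2]{LZ}, a subsequence converges to a nonzero varifold in a half-space $\{y_3\ge0\}$ which is stationary with free boundary and misses the open unit ball. It is supported in $\{y_3=0\}$, since $\Ga_\ep\subset\{-b_-\le t<0\}$. Testing with fields $fy_3\partial_3$ shows that its planes are horizontal. Testing with horizontal fields then shows that it is a constant multiple of $\{y_3=0\}$. This is a contradiction.
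\end{proof}

\section{Stacks}\label{S:stack}

From now on $\Si$ is as in Proposition \ref{P:hang}, with $V'>0$ on $(0,t_0]$, and $b=b_-$. We make no further use of \eqref{E:star}. Stability and $V'>0$ force $V(t)=O(t^3)$.

We work along a sequence $\ep\to0$ and put
\[
L=\log(1/\ep),\quad T=V^{-1}(2\ep L^2),\quad N_0=T/\sqrt\ep,\quad E_0=T\sqrt\ep,\quad r_0=\ep^{1/4}.
\]
Thus $T\to0$, $T\ge\ep^{1/3}$ and $N_0\ge\ep^{-1/6}$. We write $A\lp B$, or $A=\tO(B)$, if $|A|\le C_\eta\ep^{-\eta}B$ for every $\eta>0$. For positive quantities, $A\approx B$ means $A\lp B\lp A$, and $A\asymp B$ means that $A/B$ lies between two positive constants.

\begin{lemma}\label{L:scale}
The sequence can be chosen so that, with $\xi=e^{-V/\ep}$,
\begin{gather}
T^jV^{(j)}\lp\ep\quad\text{on }[-\ep^{2/5},T+\ep^{2/5}]\text{ for each }j\ge0,\label{E:V}\\
\int_0^T\xi\,dt\gp T,\qquad \int_0^T(tV'/\ep)^2\xi\,dt\ge(4-o(1))\int_0^T\xi\,dt.\label{E:gibbs}
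\end{gather}
\end{lemma}

\begin{proof}
If $V$ vanishes to finite order $k\ge3$, any sequence works. After rescaling $t$ by $\ep^{1/k}$, the ratio of the two integrals tends to $\int_0^\infty k^2t^{2k}e^{-t^k}/\int_0^\infty e^{-t^k}=k+1$.

Suppose that $V$ vanishes to infinite order. Then $T\ge V^{-1}(\ep)\gp1$, which gives the first part of \eqref{E:gibbs}. Interpolation between $0\le V\le2\ep L^2$ and the bounds on high derivatives gives \eqref{E:V} on $[0,T]$, and Taylor's formula extends it. Since $V/t^{100}\to0$, there are arbitrarily small $s$ with $V(t)\ge V(s)(t/s)^{100}$ on $[s,t_0]$. Take $\ep=V(s)$. Then $\int\xi\le2s$, and $\sqrt\xi$ drops by at least $e^{-1/2}-e^{-1}$ on $[s,1.01s]$. By Cauchy--Schwarz, $\int(tV'/\ep)^2\xi=4\int t^2((\sqrt\xi)')^2\ge20s$.
\end{proof}

Let $X=\partial\Si$ if $\partial\Si\neq\emptyset$, and $X=\Si$ otherwise. Necks will be placed at points of $X$ and at one point near $Z$. For such a point $x$, put $\vartheta=\pi$ if $x\in\partial\Si$ and $\vartheta=2\pi$ otherwise. Let $y$ be Fermi or normal coordinates, respectively, for $g_t$ centered at $x$. Let $G_t$ be the symmetric Neumann Green's function defined by
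\[
-\Div_{g_t}(\phi_t^2\nabla G_t(x,\cdot))\,dA_t=\delta_x-m_t,\qquad\int G_t(x,\cdot)\,dm_t=0.
\]
It has the standard expansion
\begin{equation}\label{E:green}
G_t(x,y)=c_t(x)\log\frac1{|y|}+k_t(x)+O(|y|^\alpha),\qquad c_t(x)=\frac1{\vartheta\,\phi_t(x)^2},
\end{equation}
for every $\alpha<1$. Here $k$ is smooth, and the error bound is preserved by $|y|\nabla_y$ and by derivatives in $t$ and $x$ at fixed $y$. A neck at $x$ with flux $\si$ will have waist radius $\tau=\si/(\vartheta\phi_t(x))$. Define
\begin{align*}
\ell_t(x,\si)&=c_t(x)\big(\log(2/\tau)+\tfrac12\big)+k_t(x),\\
W_t(x,x';\si,\si')&=\tfrac12\si^2\ell_t(x,\si)+\tfrac12\si'^2\ell_t(x',\si')-\si\si'G_t(x,x').
\end{align*}

\begin{definition}
A \emph{configuration} $(t,x)$ consists of depths $T\ge t_1>\dots>t_N>t_{N+1}=0$ and points $x_1,\dots,x_{N-1}\in X$, $x_N\in\Si$. With $d_i=t_i-t_{i+1}$, we require:
\begin{itemize}
\item[(A1)] $N\approx N_0$ and $d_i\approx i\ep/T$;
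\item[(A2)] $d_j\le Cd_i$ whenever $j\le i+1$;
\item[(A3)] $\dist(x_i,x_{i+1})\ge e^{-\sqrt L}$ and $b(x_N)\le d_N/10$.
\end{itemize}
The constants in (A1) and (A2) are fixed before $\ep\to0$.
\end{definition}

Put $\si_0=0$, $W(\si,t,x)=\sum_{i=1}^NW_{t_i}(x_{i-1},x_i;\si_{i-1},\si_i)$, and
\begin{equation}\label{E:K}
K(t,x)=\max_{\si\in[0,r_0]^N}\Big(\sum_i\si_i(d_i+b_i)-W(\si,t,x)\Big),
\end{equation}
where $b_N=b(x_N)$ and $b_i=0$ for $i<N$. The Hessian $W_{\si\si}$ is tridiagonal. Its diagonal entries are at least $cL$ and the others are $O(\sqrt L)$. So $W$ is strictly convex in $\si$. There is a constant $C_0$, depending only on $M$ and $\Si$, such that $\partial_{\si_i}W-d_i-b_i$ has opposite signs on the two $i$-th faces of the box
\begin{equation}\label{E:box}
d_i/(C_0L)\le\si_i\le C_0d_i/L\qquad(1\le i\le N)
\end{equation}
for small $\ep$. Hence the maximizer, denoted by $\si$, lies in this box. It satisfies
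\begin{equation}\label{E:sigma}
\partial_{\si_i}W=d_i+b_i,\qquad \si_i\partial^2_{\si_i}W=(1+o(1))(d_i+b_i),\qquad 2K=(1+o(1))\sum_i\si_i(d_i+b_i).
\end{equation}
By (A1) and \eqref{E:V} we have $V'\lp\si_i\lp r_0^2$ and $V''\lp\ep^{1/3}$.

\begin{proposition}\label{P:stack}
For small $\ep$, each configuration determines a connected embedded surface $\Ga\subset M$ with $\Ga\cap\partial M=\partial\Ga$. Its area is a smooth function
\[
|\Ga|=N|\Si|-\sum_iV(t_i)+K(t,x)+R(t,x)
\]
with the following properties.
\begin{itemize}
\item[(i)] $\partial_\la^jR(\la t,x)|_{\la=1}\lp r_0E_0$ for $j=0,1,2$, and $\partial R/\partial d_i\lp r_0\si_i$.
\item[(ii)] If two configurations differ only in $x_i$, their values of $R$ differ by $\tO(r_0\si_i^2)$.
\item[(iii)] If $(t,x)$ is a critical point of $|\Ga|$, then $\Ga$ is a free boundary minimal surface.
\end{itemize}
\end{proposition}

\begin{proof}
\textit{Step 1: The approximate surface.}
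Let $c_i$, $\tau_i$ and the coordinates $y$ at $x_i$ be those of the metric $g_{t_i}$, and put $r=|y|$. Define
\[
\zeta_i=t_i-\partial_{\si_i}W_{t_i}(x_{i-1},x_i;\si_{i-1},\si_i).
\]
By \eqref{E:sigma}, $\zeta_i=t_{i+1}+\partial_{\si_i}W_{t_{i+1}}(x_i,x_{i+1};\si_i,\si_{i+1})$ for $i<N$, and $\zeta_N=-b_N$. The $i$-th \emph{neck} is
\[
y=\tau_i\cosh s\,(\cos\theta,\sin\theta),\qquad t=\zeta_i+c_i\si_is,\qquad r\le r_0,\quad 0\le\theta\le\vartheta,
\]
with $s\ge0$ if $i=N$. It is a piece of a catenoid for the metric frozen at $(x_i,t_i)$. The $i$-th \emph{sheet} is the graph of
\[
f_i=t_i-\si_iG_{t_i}(x_i,\cdot)+\si_{i-1}G_{t_i}(x_{i-1},\cdot)
\]
outside the sets $\{r<r_0\}$ about $x_{i-1}$ and $x_i$. By \eqref{E:green} and (A3), on the annulus $r_0\le r\le2r_0$ about $x_i$ the functions $f_i$ and $f_{i+1}$ differ from $\zeta_i\pm c_i\si_i\operatorname{arccosh}(r/\tau_i)$ by $\tO(r_0\si_i)$, in all scale-invariant norms. We interpolate there with a radial cutoff and obtain a surface $\Ga_0$.

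Choose a transversal field $\mathbf n$ on $\Ga_0$ as follows. On the $i$-th neck it is rotationally symmetric, normal to the catenoid for $|s|\le1$, and parallel to $\partial_t$ for $|s|\ge2$. Its normal component there has constant length $\phi_{t_i}(x_i)$. On the $i$-th sheet it is parallel to $\partial_t$, and equals $(-1)^i\partial_t$ for $r\ge2r_0$. Let $\Ga_w$ be obtained by adding $w\mathbf n$ in coordinates.

Finally we apply to $\Ga_0$ and $\Ga_w$ the shear $(x,t)\mapsto(x,t-\chi(r/\tau_N)(b(x)-b_N))$ near $x_N$, where $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. This puts the last waist on $\partial M$, so that $\partial\Ga_w\subset\partial M$. Since $b\geq 0$, we have $|\nabla b(x_N)|\le C\sqrt{b_N}\lp r_0$. So at scale $\tau_N$ the shear is within $\tO(r_0)$ of the identity.

Give $\Ga_0$ a metric $\hat g$ which is $ds^2+d\theta^2$ on the necks and is modelled on $r^{-2}g_{t_i}$ on the $i$-th sheet. Here $r$ is extended as a smoothed distance to $\{x_{i-1},x_i\}$. This metric has uniformly bounded geometry, and each sheet or neck has area $O(L)$. Sobolev and H\"older norms refer to $\hat g$. The $i$-th \emph{block} is the union of the $i$-th sheet and neck, and
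\[
\|w\|_k=\max_i\ \si_i^{-1}\|w\|_{C^{k,1/2}(\text{block }i)}.
\]
Let $\mathcal H\subset H^1(\Ga_0)$ be the common kernel of the following functionals, which we denote by $I_a$:
\[
\int_{\text{sheet }i}w\,\beta\,dm_{t_i},\qquad\int_{\text{neck }i}w\,\eta(s)\cos\theta\,ds\,d\theta,\qquad\int_{\text{neck }i}w\,\eta(s)\sin\theta\,ds\,d\theta .
\]
The last one is omitted if $x_i\in\partial\Si$. The cutoff $\beta$ is $0$ for $r\le2r_0$ and $1$ for $r\ge4r_0$, and $\eta\ge0$ is a fixed even bump function on $(-1,1)$. There are as many functionals as parameters $(t,x)$.

\smallskip
\textit{Step 2: Expansion of the area.}
Let $\B(w)=|\Ga_w|-|\Ga_0|$ and
\[
Q(w)=\sum_i\int_{\text{sheet }i}\phi_{t_i}^2|\nabla w|^2dA_{t_i}+\sum_i\phi_{t_i}(x_i)^2\int_{\text{neck }i}\big(w_s^2+w_\theta^2-2\operatorname{sech}^2\!s\;w^2\big)ds\,d\theta.
\]
We claim that
\begin{gather}
|\Ga_0|=N|\Si|-\sum_iV(t_i)+K+\sum_i\tO(r_0\si_i^2),\label{E:zero}\\
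D\B(0)[w]=\sum_ap_aI_a(w)+\int_{\Ga_0}ew+\int_{\partial\Ga_0}e'w,\qquad\|e\|_0+\|e'\|_1\lp r_0,\label{E:one}\\
D^2\B(w)[f,f]-Q(f)\lp r_0\|f\|_{H^1}^2\qquad\text{if }\|w\|_2\lp r_0.\label{E:two}
\end{gather}

Where $\Ga_w$ is the graph of a function $f$, its area element is $(1+\phi_f^2|\nabla f|_{g_f}^2)^{1/2}dA_f$. On the $i$-th sheet, $f-t_i$ and its $\hat g$-derivatives are $\tO(\si_i)$. By \eqref{E:metric} the area element there is
\[
\big(1+\tfrac12\phi_{t_i}^2|\nabla f|^2\big)dA_{t_i}-V'(t_i)(f-t_i)\,dm_{t_i},
\]
up to terms quadratic in $(f-t_i,\nabla f)$ with coefficients $\tO(\si_i+\si_i^2/r_0^2+\sup|V''|)=\tO(r_0)$. The Euler--Lagrange expression of the displayed integrand at $f_i$ is $(\si_i-\si_{i-1}-V'(t_i))\,dm_{t_i}$. This gives the multipliers $p_a=\tO(\si_i)$. The cutoff $\beta$ adds $\tO(r_0^2\si_i)$ to $e$, and the interpolation adds $\tO(r_0\si_i)$ to $e$ and $e'$.

On the part $|s|\ge2$ of a neck, split off the term $dA_f$. Its $f$-derivative has $\hat g$-density $O(r^2|V'|)=\tO(r_0^2\si_i)$. In the remaining term, freezing the metric at $(x_i,t_i)$ makes a relative error $\tO(r_0)$. On the part $|s|\le3$, the metric at scale $\tau_i$ is within $\tO(r_0)$ of the frozen one. For the frozen metric the neck is minimal and orthogonal to the boundary planes, so its second variation depends only on the normal component. This proves \eqref{E:one} and \eqref{E:two}. It also shows that on block $i$ the integrand of $\si_i^{-2}\B$ is a smooth function of $(w,\nabla w)/\si_i$, all of whose derivatives are $\tO(1)$.

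The area of each half of the $i$-th neck exceeds that of the region $\{r\le r_0\}$ of its leaf by $\frac12c_i\si_i^2(\log(2r_0/\tau_i)-\frac12)+\tO(r_0\si_i^2)$. Integrate by parts on the sheets and use $\int G_t\,dm_t=0$. Up to the stated error, the $i$-th sheet and its adjacent half-necks have area
\[
|\Si_{t_i}|+\sum_{j=i-1,i}\big(\tfrac12\si_j|t_i-\zeta_j|-\tfrac14c_j\si_j^2\big)=|\Si_{t_i}|+\sum_{j=i-1,i}\si_j\partial_{\si_j}W_{t_i}-W_{t_i}.
\]
Summing over $i$ and using \eqref{E:sigma} gives \eqref{E:zero}.

We also need derivatives in the parameters. For a variation $(\dot t,\dot x)$ put
\[
v_i=\sum_j2^{-|i-j|}\Big(\frac{|\dot t_j|}T+\frac{|\dot d_j|}{d_j}+\frac{|\dot x_j|}{\si_j}\Big).
\]
Differentiating the first equation in \eqref{E:sigma} and inverting $W_{\si\si}$ by a Neumann series gives $|\dot\si_i|\le Cv_i\si_i$. Identify nearby surfaces by fixing $(s,\theta)$ for $r\le r_0/2$, fixing $y$ for $r_0\le r\le4r_0$, and fixing the point of $\Si$ for $r\ge8r_0$. The transition regions have bounded $\hat g$-size. Each quantity estimated above on block $i$ is an explicit expression in the metric, $G$, $b$, $V$, and the parameters with index within $2$ of $i$. By \eqref{E:V} and \eqref{E:green}, its derivative obeys the same bound multiplied by $v_i$. Along the ray $\la\mapsto(\la t,x)$ we have $v_i\le C$ and $|\ddot\si_i|\le C\si_i$, so the second derivatives along it obey the same bounds too.

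\smallskip
\textit{Step 3: The linear problem.}
We first show that
\begin{equation}\label{E:coercive}
Q(w)\gp\|w\|_{L^2}^2\qquad\text{if $w\in\mathcal H$ has mean zero on each waist }\{s=0\}.
\end{equation}
On a sheet, the constraint and the Poincar\'e inequality bound the $H^1$ norm by $L^C$ times the $L^2$ norm of the gradient. This also bounds the traces on $\{r=r_0\}$. On a neck, reflect evenly to get a full cylinder $|s|\le S$, $S\asymp L$, and expand in Fourier modes $w_k(s)$.

For $k\ge2$ the potential $k^2-2\operatorname{sech}^2s$ is at least $2$. For $k=1$ the form on the whole line is nonnegative with kernel $\operatorname{sech}s$, which the constraint excludes, and the potential is at least $\frac12$ for $|s|\ge2$. A compactness argument gives a lower bound $c\|w_1\|_{L^2}^2$ for all large $S$. For $k=0$ we have $w_0(0)=0$, so
\[
\int_0^S(w_0'^2-2\operatorname{sech}^2\!s\;w_0^2)\,ds\ge\int_0^S\tanh^2\!s\,\big((w_0/\tanh s)'\big)^2ds=:J.
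\]
Cauchy--Schwarz gives $w_0^2\le C(w_0(S)^2+LJ)$ on $[0,S]$, and likewise on $[-S,0]$. This proves \eqref{E:coercive}.

The subspace in \eqref{E:coercive} has codimension $N$ in $\mathcal H$. On the other hand, each neck carries a fixed even, compactly supported function of $s$ on which $Q$ is negative. These $N$ functions lie in $\mathcal H$ and have disjoint supports. By the min-max principle, the $N$-th eigenvalue of $Q$ on $\mathcal H$ is at most $-c$, and the next is positive and $\gp1$. Hence $Q:\mathcal H\to\mathcal H^*$ has an inverse of norm $\tO(1)$. By \eqref{E:two}, so does $D^2\B(w)$, and so does any average of such Hessians.

To get estimates which do not deteriorate with $N$ we use exponential weights, as in \cite{CoT}. Fix $i$. Let $n$ be a function with bounded gradient which equals $|i-j|+O(1)$ on block $j$ and is constant on the support of each constraint. Multiplication by $e^{\pm\kappa n}$ preserves $\mathcal H$, and conjugation by it changes $D^2\B(0)$ by $O(\kappa)$. So the bound on the inverse holds with the weight $e^{-\kappa n}$, for some $\kappa\gp1$. Since $\si_j\lp(1+|i-j|)\si_i$, we have $\sum_je^{-\kappa|i-j|}\si_j\lp\si_i$. Therefore, if $w\in\mathcal H$ solves $D^2\B(0)w=(e,e')$ modulo the $I_a$, its $H^1$ norm on block $i$ is $\tO(\si_i)(\|e\|_0+\|e'\|_1)$. Testing with fixed functions bounds the multipliers in the same way. The interior and boundary Schauder estimates give
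\[
\|w\|_2\lp\|e\|_0+\|e'\|_1 .
\]

\smallskip
\textit{Step 4: The surface $\Ga$.}
By \eqref{E:one}, Step 3 and the contraction principle, $\B|_{\mathcal H}$ has a unique critical point $w$ with $\|w\|_2\le\ep^{1/5}$. It satisfies $\|w\|_2\lp r_0$ and is smooth in the parameters. Its multipliers on block $i$ are $\tO(\si_i)$. For variations with bounded $v_i$, differentiating the equation gives $\|\dot w\|_2\lp r_0$, and the derivatives of the multipliers are $\tO(\si_i)$. We set $\Ga=\Ga_w$.

Consider a point of $\Ga_0$, before the shear, which lies between the $(i-1)$-th and $(i+1)$-th waists and whose projection is at distance $r$ from $x_i$. It lies in $\{t\geq\zeta_i\}$ on the side of sheet $i$, and in $\{t\leq\zeta_i\}$ on the side of sheet $i+1$, with
\begin{equation}\label{E:sep}
|t-\zeta_i|\ge(1-o(1))\,c_i\si_i\log(r/\tau_i).
\end{equation}
For $r\le r_0$ this is a property of the catenoid. For $r\ge r_0$ it follows from the formulas for $f_i$, $f_{i+1}$ and $\zeta_i$, because $G\ge-C$, $G(x_i,x_{i\pm1})\le C\sqrt L$ and $\log(r/\tau_i)\ge L/5$. The neighboring necks only increase $|t-\zeta_i|$. Thus the leaves $\{t=\zeta_i\}$ separate the sheets. As $\|w\|_2=o(1)$, the surface $\Ga$ is embedded.

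Since $\zeta_{N-1}>t_N>0$, only the last sheet and neck can approach $\{t=-b\}$. Let $r$ be the distance from $x_N$. For $r\ge\tau_N^{3/4}$, \eqref{E:sep} gives $t+b_N\ge(\frac14-o(1))d_N$, so $t>0$ by (A3). For $r\le\tau_N^{3/4}$ we have $b-b_N=o(\si_N)$, so \eqref{E:sep} gives $t>-b$ when $r\ge2\tau_N$. For $r\le2\tau_N$, the surface meets $\partial M$ transversally and only along the waist. It is also transversal to $\partial\Si\times(-t_0,t_0)$. Hence $\Ga\subset M$ and $\Ga\cap\partial M=\partial\Ga$.

\smallskip
\textit{Step 5: Proof of (i)--(iii).}
The function $R$ is the sum of $\B(w)$ and the error in \eqref{E:zero}. With $p_a$ now the multipliers of $w$, the expression $\B(w)-\sum p_aI_a(w)$ is stationary in $(w,p)$. So its first derivative in the parameters may be taken at fixed $(w,p)$. Step 2 gives
\[
R\lp r_0\sum_i\si_i^2,\qquad\dot R\lp r_0\sum_iv_i\si_i^2.
\]
Differentiating once more along the ray, with the bounds of Step 4, gives $\ddot R\lp r_0\sum\si_i^2$. Since $\sum_j\si_j^2\lp E_0$ and $\sum_{j\le i}\si_j^2\lp T\si_i$, this proves (i).

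For (ii), mark the second configuration by a prime. The diagonal dominance of $W_{\si\si}$ shows that $\si_j-\si_j'=O(\ep^{10})$ for $|j-i|\ge L$. So the two integrands agree up to negligible errors on those blocks. This proves (ii) for the error in \eqref{E:zero}. Next cut $w$ off, by a function constant on the support of each constraint, to get $\tilde w$ which vanishes on the blocks with $|j-i|\le L$ and equals $w$ on those with $|j-i|\ge L+3$. We can regard $\tilde w$ as an element of $\mathcal H'$. Then
\[
\B(w)-\B'(\tilde w)\lp r_0\si_i^2,\qquad\|D\B'(\tilde w)\|_{\mathcal H'^*}\lp r_0\si_i.
\]
Inverting the average of $D^2\B'$ between $\tilde w$ and $w'$ gives $\|w'-\tilde w\|_{H^1}\lp r_0\si_i$. Hence $\B'(w')-\B'(\tilde w)\lp r_0^2\si_i^2$, and (ii) follows.

For (iii), take a variation with $|\dot t_i|+|\dot x_i|\le\si_i$ for all $i$, so that the $v_i$ are bounded. Write the velocity of $\Ga$ as $f\mathbf n$ plus a field tangent to $\Ga$. The derivative of the area is $\sum p_aI_a(f)$. On the support of $\beta$ in the $i$-th sheet,
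\[
(-1)^if=\dot t_i-\dot\si_iG_{t_i}(x_i,\cdot)+\dot\si_{i-1}G_{t_i}(x_{i-1},\cdot)+\tO(r_0\si_i).
\]
On the part $|s|\le1$ of the $i$-th neck, the velocity is the translation $\dot x_i$, plus a rotationally symmetric field, plus $\tO(r_0\si_i)$. So, after normalizing factors $\pm C^{\pm1}$, the numbers $I_a(f)$ are the components of $(\dot t_i,\dot x_i)$ up to errors $\tO(r_0\si_i)$. The linear map $(\dot t,\dot x)\mapsto(I_a(f))$ is thus close to the identity in the weighted maximum norm, and is invertible. At a critical point all $p_a$ therefore vanish, and $\Ga$ is stationary with free boundary.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:main}

Assume \eqref{E:star}. By Propositions \ref{P:hang} and \ref{P:stack}, we obtain a contradiction once we find a configuration which is critical for $|\Ga|$.

We begin with a continuous model of the stack. For $0\le\si\le r_0$ let
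\[
\overline W_t(\si)=\max\{W_t(x,x';\si,\si):\ x,x'\in X,\ \dist(x,x')\ge e^{-\sqrt L}\}.
\]
Each function in the maximum is convex and comparable to $\si^2\log(1/\si)$. Its logarithm has derivative $2+o(1)$ in $\log\si$ and bounded derivative in $t$. The maximum inherits these properties. So its inverse $\psi(t,\cdot)$, which we use on $[0,3\ep L^2]$, is concave and increasing, and
\begin{equation}\label{E:psi}
\psi\asymp\sqrt{u/\log(1/u)},\qquad u\,\psi_u=(\tfrac12+o(1))\psi,\qquad|\psi_t|\le C\psi.
\end{equation}
Here $\psi_u$ is the right derivative. Concavity gives $|\psi(t,u)-\psi(t,u')|\le C|u-u'|^{1/2}$. Put
\[
h=\ep^{1/200},\qquad\Delta(t,u)=2\psi(t,u)-\psi(t,u+hu)-\psi(t,u-hu)\ge0.
\]
Concavity also gives
\begin{equation}\label{E:Delta}
\psi(t,u+h\chi u)\ge\psi(t,u)+h\chi u\,\psi_u(t,u)-\Delta(t,u)\qquad\text{for }|\chi|\le1.
\end{equation}

The next lemma selects the energy level. The sign of $D$ will give concavity under stretching, although $V''$ need not have a sign.

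\begin{lemma}\label{L:level}
There is $\mu\in(0,\ep L^2)$ such that $T_*=V^{-1}(\mu)$ and $u=\mu-V$ satisfy
\begin{gather*}
D(\mu):=\int_0^{T_*}\big(t^2V''\psi_u(t,u)-\tfrac32\psi(t,u)\big)dt\ge0,\\
T_*\gp T,\qquad V'(T_*)\gp\ep/T,\qquad\int_0^{T_*}\Delta(t,u)\,dt\lp h^2E_0.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\Psi(t)=\ep^{-1}\int_0^{\ep L^2}\psi(t,u)e^{-u/\ep}du$. Then $\Psi\approx\sqrt\ep$ and $|\Psi'|\le C\Psi$. Substitute $\mu=V(t)+u$, and integrate by parts first in $u$ and then in $t$. Up to errors $O(e^{-L^2})$,
\[
\int_0^{\ep L^2}\!\!D(\mu)e^{-\mu/\ep}d\mu=\int_0^T(t^2V''-\tfrac32\ep)\Psi\xi\,dt=\int_0^T\Big(\frac{t^2V'^2}{\ep}\Psi-V'(t^2\Psi)'-\tfrac32\ep\Psi\Big)\xi\,dt.
\]
We have $\Psi=(1+o(1))\Psi(0)$, $(t^2\Psi)'=(2+o(1))t\Psi(0)$, and $\int tV'\xi\le\ep\int\xi$. By \eqref{E:gibbs}, the right side is at least $(4-2-\frac32-o(1))\ep\Psi(0)\int\xi\gp\ep E_0$.

By \eqref{E:V} and \eqref{E:psi}, $D(\mu)\lp\ep\int_0^{T_*}(\mu-V)^{-1/2}dt$. H\"older's inequality and Fubini's theorem give $\int|D|^{3/2}d\mu\lp\ep E_0^{3/2}$. By H\"older's inequality again, $\{D\ge0\}$ has measure $\kappa\ep$ with $\kappa\gp1$.

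We discard three sets of levels, each of measure at most $\kappa\ep/4$. The first is $\{\mu\le\kappa\ep/4\}$; outside it $T_*\gp T$ by \eqref{E:V}. The second is the image under $V$ of $\{V'\le\kappa\ep/(4T)\}$. For the third, observe that $\int_0^{\ep L^2}\Delta\,du$ is, up to sign, a second difference of step $h$ at $a=1$ of the $C^{1,1}$ function $a\mapsto a^{-1}\int_0^{a\ep L^2}\psi\,du$. So $\iint\Delta\,du\,dt\lp h^2\ep E_0$. Markov's inequality gives the last assertion outside a set of the required size.
\end{proof}

Fix this $\mu$. By \eqref{E:V}, $V'=(1+o(1))V'(T_*)$ within distance $hT$ of $T_*$, and $V'\ge\frac12V'(T_*)$ within a distance $\gp T$. Since $V$ is increasing,
\begin{equation}\label{E:u}
u(t)\approx\ep(T_*-t)/T\qquad\text{on }[0,T_*).
\end{equation}
Also $T-T_*\gp T$. Define
\[
\rho(t)=\psi_u(t,u(t)),\qquad E_*=\int_0^{T_*}\psi(t,u(t))\,dt\approx E_0,\qquad\E=K+\sum_iu(t_i)+R.
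\]
For fixed $N$, the function $\E$ differs from $|\Ga|$ by a constant. We call a configuration \emph{efficient} if $t_1=T_*$ and $\E\le E_*+h^2E_0$. The sheets of such a configuration have density $\rho$, in the following sense.

\begin{lemma}\label{L:lower}
\textup{(a)} If $|t_1-T_*|\le aT$ with $a\le1$, then $\E\ge E_*-\tO((a^{3/2}+\ep^{1/12})E_0)$.

\textup{(b)} If $(t,x)$ is efficient and $|\varphi|+T|\varphi'|\lp\ep$, then
\[
\sum_i\varphi(t_i)=\int_0^{T_*}\varphi\rho\,dt+\tO(h^{1/3}E_0).
\]
\end{lemma}

\begin{proof}
Let $\chi(t)$ satisfy $|\chi|\le1$ and $T|\chi'|\le1/h$. Put $\tilde u=(1+h\chi)u_+$ and $\tilde\si(t)=\psi(t,\tilde u(t))$. Each gap has length $\tO(T/N_0)$, so $\tilde\si$ varies by $\tO(\sqrt{\ep/N_0})$ across it. We test \eqref{E:K} with $\si_i=\tilde\si(t_i)$. For $1<i<N$ the $i$-th term of $W$ is at most $\tilde u(t_i)+\tO(\ep N_0^{-1/2})$, by the definition of $\psi$. The two end terms are $\tO(\ep)$. With Proposition \ref{P:stack}(i) we get
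\begin{equation}\label{E:lower}
\E\ge\int_0^{t_1}\tilde\si\,dt+\sum_i(u-\tilde u)(t_i)-\tO(\ep^{1/12}E_0).
\end{equation}
By (A1), only $\tO(1+\sqrt a\,N_0)$ of the $t_i$ lie within $aT$ of $t_1$. So (a) follows by taking $\chi=0$.

If $(t,x)$ is efficient, then \eqref{E:lower} for $\pm\chi$, together with \eqref{E:Delta} and Lemma \ref{L:level}, gives
\[
\sum_i(\chi u)(t_i)-\int_0^{T_*}\chi u\rho\,dt\lp hE_0.
\]
To prove (b) we may assume $|\varphi|+T|\varphi'|\le\ep$. Take $\chi=\kappa\varphi/\max\{u,\kappa\ep\}$ with $\kappa=h^{2/3}$. Then $\chi u=\kappa\varphi$ outside $\{u\le\kappa\ep\}$. By \eqref{E:u}, (A1) and \eqref{E:psi}, that set contains $\tO(\sqrt\kappa N_0)$ of the $t_i$, and its $\rho$-mass has the same bound. The total error is $\tO((h/\kappa+\sqrt\kappa)E_0)$.
\end{proof}

\begin{lemma}\label{L:concave}
If $(t,x)$ is efficient and $|\la-1|\le\sqrt h$, then $\partial_\la^2\E(\la t,x)$ is $\tO(E_0)$ and is at most $-E_*/4$.
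\end{lemma}

\begin{proof}
Differentiating \eqref{E:K} gives $|\partial_\la K|\le CK$ and
\[
\partial_\la^2K=q\cdot W_{\si\si}^{-1}q-\partial_\la^2W,\qquad q_i=d_i-\partial_\la\partial_{\si_i}W=(1+O(T))d_i.
\]
Here $\partial_\la^2W=O(T^2K)$. By \eqref{E:sigma} and diagonal dominance, $|\partial_\la^2K|\le(2+o(1))K(t,x)$. Lemma \ref{L:lower}(b) with $\varphi=u$, together with \eqref{E:psi}, gives $\sum u(t_i)=(\frac12+o(1))E_*$. So $K(t,x)\le(\frac12+o(1))E_*$. Next take $\varphi=t^2V''$. By \eqref{E:V} and $D(\mu)\ge0$,
\[
\sum_it_i^2V''(\la t_i)=\int_0^{T_*}t^2V''\rho\,dt+\tO(h^{1/3}E_0)\ge(\tfrac32-o(1))E_*.
\]
This sum is $\tO(E_0)$, and $\partial_\la^2R=o(E_*)$. Hence $\partial_\la^2\E\le(1-\frac32+o(1))E_*$.
\end{proof}

\begin{lemma}\label{L:model}
There is a configuration $(\bar t,\bar x)$ with $\bar t_1=T_*$ and $\bar x_N\in Z$ such that
\begin{equation}\label{E:model}
\bar d_i\asymp L\sum_{j\le i}V'(\bar t_j)\quad\text{for all }i,\qquad\max_{|\la-1|\le\sqrt h}\E(\la\bar t,\bar x)\le E_*+h^2E_0.
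\end{equation}
\end{lemma}

\begin{proof}
We define it recursively from $\bar t_1=T_*$, writing $u_i=u(\bar t_i)$ and $\bar\si_i=\psi(\bar t_i,u_i)$. Divide the indices into runs of length $\lceil\sqrt{N_0}\rceil$. At the first index $j$ of a run choose a pair of points attaining $\overline W_{\bar t_j}(\bar\si_j)$. Let $\bar x_i$ alternate between them during the run, and let $\bar x_i^*$ be the other point. Set $\bar t_{i+1}=\bar t_i-\bar d_i$, where
\[
\bar d_1=LV'(T_*),\qquad\bar d_i=2\,\partial_\si W_{\bar t_i}(\bar x_i,\bar x_i^*;\si,\bar\si_i)\big|_{\si=\bar\si_i}\quad(i\ge2).
\]
Stop at the first $N$ with $\bar t_N\le2\bar d_N$. Reset $\bar d_N=\bar t_N$ and put $\bar x_N$ in $Z$. Finally move one point at each junction of runs, and $\bar x_{N-1}$, if this is needed for (A3).

Since $u_i\ge u_2\asymp LV'(T_*)^2\ge\ep^3$, we have $\bar d_i\asymp\sqrt{Lu_i}$ for $i\ge2$. Let $F_i$ be the mean of $V'$ over the $i$-th gap, so that $u_{i+1}-u_i=F_i\bar d_i$. We claim that $LF_i^2\le Cu_i$ for $i\ge2$. If $T_*-\bar t_i\le hT/2$, this follows from $F_i\le2V'(T_*)$. Otherwise $u_i\gp h\ep$ and $F_i^2\lp\ep^{4/3}$. So $u_{i+1}\le Cu_i$ for $i\geq2$, and for all $i<N$,
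\[
\bar d_i\asymp\sqrt{Lu_{i+1}},\qquad\sqrt{u_{i+1}}-\sqrt{u_i}\asymp\sqrt L\,F_i.
\]
This gives (A2) and $\bar d_i\asymp L\sum_{j\le i}F_j$. By \eqref{E:u}, each step increases $(T_*-\bar t_i)^{1/2}$ by an amount $\approx\sqrt{\ep/T}$, which gives (A1). As $F_j-V'(\bar t_j)\lp\ep/(TN_0)$, the first part of \eqref{E:model} follows.

Call an index exceptional if it is within $3$ of a junction or of an end. There are $\tO(\sqrt{N_0})$ of them. Within a run $\bar\si_i$ varies by $\tO(\sqrt\ep N_0^{-1/4})$, and in one step by $\tO(\sqrt{\ep/N_0})$. For the other indices we therefore have
\[
W_{\bar t_i}(\bar x_{i-1},\bar x_i;\bar\si_{i-1},\bar\si_i)=u_i+\tO(\ep N_0^{-1/4}),\qquad\partial_{\si_i}W(\bar\si)=\bar d_i+\tO(\sqrt{\ep/N_0}).
\]
For exceptional indices the errors are $\tO(\ep)$ and $\tO(\sqrt\ep)$. By the uniform convexity of $W$,
\[
K\le\sum_i\bar\si_i\bar d_i-W(\bar\si)+|\bar d-\partial_\si W(\bar\si)|^2\le E_*-\sum_iu_i+\tO(N_0^{-1/4}E_0).
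\]
Thus $\E(\bar t,\bar x)\le E_*+\tO(\ep^{1/24}E_0)$, and the configuration is efficient. By Lemma \ref{L:lower}(a), $\E(\la\bar t,\bar x)\ge E_*-\tO(\ep^{1/24}E_0)$ at $\la=1\pm\ep^{1/36}$. Taylor's formula and Lemma \ref{L:concave} give $\partial_\la\E\lp\ep^{1/72}E_0$ at $\la=1$. Concavity now gives the second part of \eqref{E:model}.
\end{proof}

We can now find the critical point. Keep $N$ as in Lemma \ref{L:model}. For a large constant $\Lambda$, let $\mathcal C$ be the compact set of configurations with
\[
t_1=T_*,\qquad\bar d_i/\Lambda\le d_i\le\Lambda\bar d_i,\qquad\dist(x_i,x_{i+1})\ge e^{-\sqrt L},\qquad b(x_N)\le\bar d_N/(20\Lambda).
\]
For $(t,x)\in\mathcal C$ and $|\la-1|\le\sqrt h$, the pair $(\la t,x)$ is a configuration. Let $(t,x)$ minimize
\[
\widehat\E(t,x)=\max_{|\la-1|\le\sqrt h}\E(\la t,x)
\]
over $\mathcal C$. By Lemma \ref{L:model}, $\widehat\E(t,x)\le E_*+h^2E_0$, so $(t,x)$ is efficient. By Lemma \ref{L:lower}(a), $\E(t,x)\ge E_*-h^2E_0$. Taylor's formula at $\la=1\pm h$ gives $\partial_\la\E\lp hE_0$ at $\la=1$. By Lemma \ref{L:concave}, the maximum is attained at a unique, nondegenerate, interior point $\la=1+\tO(h)$. So near $(t,x)$ the function $\widehat\E$ extends to a smooth function which is homogeneous of degree zero in $t$. It suffices to show that $(t,x)$ is critical for this extension, since then $(\la t,x)$ is critical for $\E$.

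\smallskip
\textit{Claim 1: The derivatives $\gamma_i=\partial\widehat\E/\partial d_i$ all vanish.}

\textit{Proof of Claim 1:} Both $t$ and $\bar t$ are decreasing sequences of length $N$. Hence $\sum|t_i-\bar t_i|$ is the maximum of $\sum(\varphi(t_i)-\varphi(\bar t_i))$ over $1$-Lipschitz functions $\varphi$. By Lemma \ref{L:lower}(b) it is $\tO(h^{1/3}N_0T)$. The gaps are $\tO(T/N_0)$, so $t_i-\bar t_i\lp h^{1/6}T$ for every $i$. By \eqref{E:V}, (A1) and \eqref{E:model},
\[
\sum_{j\le i}V'(\la t_j)=(1+o(1))\sum_{j\le i}V'(\bar t_j)\asymp\bar d_i/L.
\]
By (A2), $\sum_{j\le i}|\partial_{t_j}W|\le C\sum_{j\le i}\si_jd_j\le CT\si_i$. With Proposition \ref{P:stack}(i) this gives
\[
\gamma_i/\la=(1+o(1))\si_i-\sum_{j\le i}V'(\la t_j).
\]
The constants in \eqref{E:box} and \eqref{E:model} do not depend on $\Lambda$. So for $\Lambda$ large and then $\ep$ small, $\gamma_i>0$ if $d_i$ is at its upper bound, and $\gamma_i<0$ if it is at its lower bound.

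We are minimizing under the constraint $\sum d_i=T_*$. So there is a number $\gamma$ such that $\gamma_i\le\gamma$ at upper bounds, $\gamma_i\ge\gamma$ at lower bounds, and $\gamma_i=\gamma$ otherwise. If an upper bound is attained, then $\gamma>0$, no lower bound is attained, and all $\gamma_i$ are positive. This contradicts the homogeneity relation $\sum d_i\gamma_i=0$. Lower bounds are excluded in the same way. Hence all $\gamma_i$ are equal, and they vanish.

\smallskip
\textit{Claim 2: The inequalities on $x$ in the definition of $\mathcal C$ are strict.}

\textit{Proof of Claim 2:} Let $x'$ be another choice of points, let $|\la-1|\le\sqrt h$, and let $\si$ be the maximizer for $(\la t,x')$. By \eqref{E:K},
\begin{equation}\label{E:move}
K(\la t,x)-K(\la t,x')\ge\si_N\big(b(x_N)-b(x_N')\big)+W(\si,\la t,x')-W(\si,\la t,x).
\end{equation}

Suppose that $\dist(x_i,x_{i+1})=e^{-\sqrt L}$. Move $x_i$ within $X$ by at most $5/L$, to a point at distance at least $1/L$ from both neighbors. The terms $\ell$ change by $O(1)$. The two Green's functions involving $x_i$ were at least $c\sqrt L$ and $-C$, and are now at most $C\log L$. So the right side of \eqref{E:move} is at least $c\sqrt L\,\si_i^2$.

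Suppose that $b(x_N)=\bar d_N/(20\Lambda)$. Let $z$ be a point of $Z$ nearest to $x_N$; its distance from $x_N$ is $o(1)$. Move $x_{N-1}$ by at most $5/L$, to a point at distance at least $1/L$ from $x_{N-2}$, $x_N$ and $z$. Then move $x_N$ to $z$. This changes $W$ by $o(L\si_N^2)$, while $\si_Nb(x_N)\ge cL\si_N^2$.

In both cases $(t,x')\in\mathcal C$, and Proposition \ref{P:stack}(ii) gives $\E(\la t,x')<\E(\la t,x)$ for every $\la$. This contradicts the minimality of $(t,x)$, and proves the claim.

\smallskip
By Claim 2, the derivatives of $\widehat\E$ in $x$ vanish as well. Proposition \ref{P:stack}(iii) now gives a properly embedded free boundary minimal surface, contrary to \eqref{E:star}. In $\R^3$ such a surface has nonempty boundary, because there are no closed minimal surfaces. Theorem \ref{T:main} is proved. \qed

\section{Proof of Theorem \ref{T:example}}\label{S:example}

Put $k=2n+2$, $A=1-|x|^2$, $B=z+|x|^2$ and $F=AB-\ep z^k$. On $M\cap\{F=0\}$ we have $zF_z=A(z-kB)$, which is negative when $z\neq0$. When $z=0$, either $x=0$ and $F_z=1$, or $|x|=1$ and $\nabla F=(-2x,0)$. So $M$ is a smooth compact domain, and its outer normal $\nu$ satisfies
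\begin{equation}\label{E:nu}
\nu_z>0\ \text{ if }z>0,\qquad\nu_z<0\ \text{ if }z\le0\text{ and }|x|<1.
\end{equation}
The disc $D=M\cap\{z=0\}$ is a free boundary minimal hypersurface with touching set $\{0\}$. Horizontal slices show that the width is at most $|D|$. It therefore suffices to prove that a connected free boundary minimal hypersurface $\Ga$ with $|\Ga|\le|D|$ equals $D$.

Fix a large number $H_0$, and take $\ep$ small in terms of $H_0$. On $\partial M\cap\{z\le H_0\}$ we have $\ep|z|^{k-1}=o(\sqrt{AB})$, and $A=o(1)$ wherever $B\ge2$. Hence $|\nabla F|\le C(A+B)$ there, and the field $Y=(x,-3)$ satisfies
\[
-Y\cdot\nabla F=2|x|^2B+(3-2|x|^2)A-3k\ep z^{k-1}\ge c(A+B).
\]
So $Y\cdot\nu\ge c$, with $c$ independent of $H_0$ and $\ep$. If $0<z\le H_0$, then $B\ge z$ gives $A\le\ep z^{k-1}$. Thus $B\ge\frac12$ and $\nu_z\le C\ep z^{k-1}$.

Let $\varphi\ge0$ be a Lipschitz function on $\Ga$ supported in $\{z\le H_0\}$. The first variation formula for $\varphi Y$ gives $\int_{\partial\Ga}\varphi\le C\int_\Ga(\varphi+|\nabla\varphi|)$. Together with the Michael--Simon inequality \cite{MS}, this yields
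\begin{equation}\label{E:sobolev}
\|\varphi\|_{L^{n/(n-1)}(\Ga)}\le C\int_\Ga|\nabla\varphi|\qquad\text{if }|\{\varphi>0\}|\le c.
\end{equation}
In particular $|\Ga\cap B_r(p)|\ge cr^n$ for $r\le1$ and $p\in\Ga\cap\{z\le H_0-1\}$.

The function $z$ is harmonic on $\Ga$, with conormal derivative $\nu_z$. By \eqref{E:nu} and the maximum principle, $\min_\Ga z\le0$. The area bound then gives $H:=\max_\Ga z\le H_0-1$ if $H_0$ was chosen large, and consequently $|\partial\Ga|\le C$. Since $\int_{\partial\Ga}\nu_z=0$,
\begin{equation}\label{E:tilt}
\int_\Ga|\nabla z|^2=\int_{\partial\Ga}z\nu_z\le2H_0\int_{\partial\Ga\cap\{z>0\}}\nu_z\le C\ep H_+^{2n+1}.
\end{equation}

Suppose that $H>0$. Divide $[0,H]$ into a fixed large number of equal intervals. Over one of them, $\Ga$ has area small enough for \eqref{E:sobolev}. Apply \eqref{E:sobolev} to a bump function of $z$ on that interval. As $\Ga$ is connected, it meets the middle level, and we obtain $cH^{n-1}\le CH^{-1}\int_\Ga|\nabla z|$. By \eqref{E:tilt}, $H^{2n}\le C\ep H^{2n+1}$. This is impossible for small $\ep$, because $H\le H_0$.

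So $H\le0$, and $z$ is constant on $\Ga$ by \eqref{E:tilt}. Then $\nu_z=0$ along $\partial\Ga$, and \eqref{E:nu} gives $\partial\Ga\subset\partial D$. Hence $\Ga=D$. \qed

\end{document}
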